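# Uniform approximation of the 2d Euler and Navier–Stokes equations by point vortices, down to the interparticle scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ planar vortices with the exact Biot–Savart interaction and Brownian noise of viscosity $\nu\in[0,1]$. We prove that Hölder solutions of the vorticity equation are Lipschitz stable in $\dot B^{-2}_{\infty,\infty}$ among all nonnegative measure solutions, uniformly in $\nu$. For inviscid vortices this is a deterministic local law. If the empirical measure mollified at scale $h$ has uniform error $O(1/(Nh^2))$ for all $h$ initially, the same holds at later times, with no condition on the energy or on the distances between vortices. For independent initial positions and vorticity of variable sign, we obtain the optimal uniform error $\sqrt{\log N/(Nh^2)}$ with constants independent of $\nu\in[0,1]$. The proofs use the heat semigroup in a frame carried by the particles.

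## 1. Introduction

This paper concerns the approximation of a planar incompressible flow by point vortices, in the supremum norm. The vorticity $\xi$ and the velocity $u$ of a fluid with viscosity $\nu\ge0$ satisfy

$$\partial_t\xi+u\cdot\nabla\xi=\nu\Delta\xi,\qquad u=K*\xi,\qquad \xi_0=\xi^{\rm ini},\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.\tag{1.1}$$

This is the Navier–Stokes equation for $\nu>0$ and the Euler equation for $\nu=0$. We set $K(0)=0$.

Given circulations $\gamma_1,\dots,\gamma_N$, distinct initial positions and independent planar Brownian motions $W^i$, the vortex system is

$$dX^i_t=\sum_{j\ne i}\gamma_jK(X^i_t-X^j_t)\,dt+\sqrt{2\nu}\,dW^i_t,\qquad S_t:=\sum_i\gamma_i\delta_{X^i_t}.\tag{1.2}$$

For $\nu>0$ it has a unique global solution without collisions, whatever the circulations [Os] (see also [FHM]). For $\nu=0$ and positive circulations, the same follows from conservation of energy and moment of inertia.

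For an odd kernel $J$, define the symmetric bilinear form

$$B_J(\mu,\mu';\phi):=\frac12\iint J(x-x')\cdot\big(\nabla\phi(x)-\nabla\phi(x')\big)\,d\mu(x)\,d\mu'(x').$$

For $\phi\in C_b^{1,2}([0,T]\times\mathbb R^2)$, Itô's formula gives

$$\langle S_t,\phi_t\rangle=\langle S_0,\phi_0\rangle+\int_0^t\Big[\langle S_s,(\partial_s+\nu\Delta)\phi_s\rangle+B_K(S_s,S_s;\phi_s)\Big]ds+\sqrt{2\nu}\sum_i\gamma_i\int_0^t\nabla\phi_s(X^i_s)\cdot dW^i_s.\tag{1.3}$$

A *measure solution* of (1.1) is a narrowly continuous family of finite measures that satisfies (1.3) without the stochastic integral. In particular, $S$ is a measure solution when $\nu=0$.

Our object is the mollified empirical measure $V_h*S_t$, where $V_h(x)=h^{-2}V(x/h)$. Flandoli, Olivera and Simon [FOS] proved that it converges to $\xi$ locally uniformly. They take $h=N^{-\beta}$ with $\beta$ below a threshold smaller than $1/4$, mollify the kernel at scale $h$, truncate the drift and fix $\nu>0$. They point out that their method does not reach the Euler equation.

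Here the interaction is exact, $h$ may go down to the interparticle distance, and the estimates are quantitative and uniform in $\nu\in[0,1]$.

### 1.1. Related works

Chorin [Ch] introduced the random vortex method. Marchioro and Pulvirenti [MP] treated Euler and Navier–Stokes together, with a regularized kernel and in a weak topology. Rates for regularized kernels were obtained by Long [Lo] and, for moderate interactions, by Olivera, Richard and Tomašević [ORT].

For the exact kernel with noise, propagation of chaos is proved in [FHM], and relative entropy bounds in [JW, FW]. The estimate of Jabin and Wang for identical vortices on the torus allows vanishing viscosity. A bounded entropy transfers local estimates from independent samples at a fixed time, but it requires nearly independent initial positions.

Without noise, Goodman, Hou and Lowengrub [GHL] proved convergence from lattice data, and Schochet [Sc] proved weak convergence for vorticity of one sign. Hauray [Ha] proved stability in the infinite Wasserstein distance for less singular kernels, under a separation condition. The modulated energy method [Du, Se, Ro] handles general configurations of one sign. Its control is global in space: an energy error of order $1/N$ bounds the mollified error by $N^{-1/2}h^{-2}$, which again stops at $h=N^{-1/4}$. Nguyen and Serfaty [NS] recently proved mean-field limits for a large class of singular flows using a multiscale mollification metric. Following many mollification scales at once is therefore not a new idea.

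Local laws at the smallest scales are known for Coulomb gases *in equilibrium* [Le, BBNY, AS]. We know of no earlier result that propagates such a law for arbitrary configurations under the vortex dynamics.

We use the symmetrized form $B_K$ of Delort [De] and Schochet. The heat characterization of Besov norms is standard, as is the use of Lagrangian frames for estimates uniform in $\nu$; see [BCD].

### 1.2. Notations and results

- $G_\ell(x)=(4\pi\ell^2)^{-1}e^{-|x|^2/4\ell^2}$ is the kernel of $e^{\ell^2\Delta}$.
- For a finite signed measure $\zeta$, put
$$[\zeta]_\ell:=\ell^2\|G_\ell*\zeta\|_\infty,\qquad \|\zeta\|_*:=\sup_{\ell>0}[\zeta]_\ell\le\frac{|\zeta|(\mathbb R^2)}{4\pi}.$$
Thus $\|\cdot\|_*$ is the norm of $\dot B^{-2}_{\infty,\infty}$.
- A *gauge with core* $\rho\in(0,1]$ is a nondecreasing function $m$ on $(0,\infty)$ such that $m(\ell)/\ell$ is nonincreasing, $m=\rho^2$ on $(0,\rho]$, and $m$ is constant on $[1,\infty)$. We put
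$$\|\zeta\|_m:=\sup_{\ell>0}[\zeta]_\ell/m(\ell).$$
- $N\ge3$ and $\sigma:=\sqrt{\log N/N}$.

**Assumption 1.1.** Fix $T>0$, $\Gamma\ge1$, a probability density $V\in C_0^\infty(\mathbb R^2)$, and a bounded, integrable, uniformly Hölder continuous function $\xi^{\rm ini}$. The viscosity $\nu$ is any number in $[0,1]$.

Let $\xi$ be the solution of (1.1) with vorticity in $L^1\cap L^\infty$ [MB, Be]. There are $r\in(0,1)$ and $\Lambda$, independent of $\nu$, such that

$$\|\xi_t\|_{L^1}+\|\xi_t\|_{C^r}\le\Lambda\qquad(t\le T).\tag{1.4}$$

Indeed, the $L^1$ and $L^\infty$ norms do not increase, so $u$ is log-Lipschitz uniformly in $\nu$. The inverse of the flow of $u$ with additive noise is then uniformly Hölder, because the noise cancels in differences. Finally, $\xi_t$ is the expectation of $\xi^{\rm ini}$ composed with this inverse.

Constants $C$, and those implicit in $\lesssim$, may depend on the fixed data and on the parameters $R,q$ below. **They never depend on $N$, $\nu$, $h$ or the gauge.**

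**Theorem 1.2.** *Let $\mu$ be a nonnegative measure solution of (1.1) of mass at most $\Gamma$. For every gauge $m$,*

$$\|\mu_0-\xi^{\rm ini}\|_m\le1\quad\Longrightarrow\quad\sup_{t\le T}\|\mu_t-\xi_t\|_m\le C.$$

*In particular,*

$$\sup_{t\le T}\|\mu_t-\xi_t\|_*\le C\,\|\mu_0-\xi^{\rm ini}\|_*.\tag{1.5}$$

For $\nu=0$ this applies to every configuration of positive point vortices with total circulation at most $\Gamma$. The next theorem includes the noise.

**Theorem 1.3.** *Let $0<\gamma_i\le\Gamma/N$, and let $m$ be a gauge such that*

$$m(\ell)\ge\max\big\{1/N,\ \sigma(\ell\wedge\sqrt\nu)\big\}\qquad(\ell>0).\tag{1.6}$$

*For all $R,q\ge1$ and every initial configuration with $\|S_0-\xi^{\rm ini}\|_m\le R$,*

$$\mathbb P\Big(\sup_{t\le T}\|S_t-\xi_t\|_m>C\Big)\le CN^{-q}.$$

**Corollary 1.4.** *Let $\xi^{\rm ini}$ be a probability density and $q\ge1$. Each of the following holds with probability at least $1-CN^{-q}$.*

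*(a) If $\gamma_i=1/N$ and the initial positions are independent with density $\xi^{\rm ini}$, then*

$$\sup_{t\le T}\|V_h*(S_t-\xi_t)\|_\infty\le C\sqrt{\frac{\log N}{Nh^2}}\qquad\text{for all }h\in[\sigma,1].\tag{1.7}$$

*(b) Let $\xi^{\rm ini}$ have compact support. In each cell of positive mass of a square grid, place one vortex at the centre of mass, with that mass as its circulation. Then*

$$\sup_{t\le T}\|V_h*(S_t-\xi_t)\|_\infty\le\frac C{h^2}\Big(\frac1N+\sigma\min\{h\vee\sigma,\sqrt\nu\}\Big)\qquad\text{for all }h>0.\tag{1.8}$$

Random initial positions are always independent of the Brownian motions. Theorem A.1 extends (1.7) to vorticity of variable sign, again for every $\nu\in[0,1]$.

**Remark 1.5.** Since $\|V_h*\xi_t-\xi_t\|_\infty\lesssim h^r$, part (a) gives uniform convergence on $[0,T]\times\mathbb R^2$ for $h=N^{-\beta}$ and every $\beta\in(0,1/2)$. At these scales the rate (1.7) is already optimal at $t=0$ [GG].

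Letting $\ell\to0$ gives $\|S_t-\xi_t\|_*\ge\max_i\gamma_i/4\pi$. The order $1/N$ propagated by (1.5) is therefore also optimal. At fixed $h$, the error in (1.8) is $O(1/N+\sqrt{\nu\log N/N})$.

**Remark 1.6.** The proof of Theorem 1.2 does not use incompressibility, except to obtain (1.4). It applies unchanged to $K(x)=Mx/|x|^2$ for any constant matrix $M$, on any interval where a solution satisfies (1.4). This includes the repulsive and attractive planar Coulomb gradient flows.

**Remark 1.7.** The constants grow with $T$. We do not prove a lower bound matching the noise term in (1.8). For variable sign we treat only independent initial positions.

Section 2 proves the results above from two estimates, which are established in Section 3. Appendix A treats vorticity of variable sign. Appendix B derives consequences for the positions of individual vortices.

## 2. Strategy of the proofs

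There are three steps.

1. We write the equation for the error in mild form, at each scale, in a frame moving with the mollified empirical velocity. This removes the transport term that would otherwise require parabolic smoothing.
2. We bound the remaining terms *linearly* in the gauge. Above the core the relative error decays geometrically with the scale. Below the core, the symmetrized kernel is bounded and only the local mass matters.
3. We close a continuity argument in which the gauge and its core grow in time.

Throughout, $\zeta_t$ denotes $S_t-\xi_t$. For Theorem 1.2, read $\mu$ in place of $S$ and omit the martingales.

### 2.1. The heat semigroup

Split $K=K^{<\ell}+K^{>\ell}$, where

$$K^{<\ell}(x)=K(x)e^{-|x|^2/4\ell^2},\qquad K^{>\ell}=\int_\ell^\infty k_b\,db,\qquad k_b(x)=\frac{x^\perp}{b}G_b(x).\tag{2.1}$$

The kernel $k_b$ is odd, and $\|\nabla^jk_b\|_{L^1}=C_jb^{-j}$. For a Schwartz function on $\mathbb R^2$ or $\mathbb R^4$, write

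$$|\phi|_{\ell,k}:=\sum_{j\le k}\ell^j\|\nabla^j\phi\|_{L^1}.$$

**Lemma 2.1.** *If $[\zeta]_b\le a$ and $[\zeta']_b\le a'$ for all $b\le\ell$, then*

$$|\langle\zeta,\phi\rangle|\lesssim a\ell^{-2}|\phi|_{\ell,4},\qquad |\langle\zeta\otimes\zeta',\Psi\rangle|\lesssim aa'\ell^{-4}|\Psi|_{\ell,8}.$$

*Proof.* Taylor's formula for the semigroup reads

$$\phi=e^{\ell^2\Delta}(\phi-\ell^2\Delta\phi)+\int_0^{\ell^2}s\,e^{s\Delta}\Delta^2\phi\,ds.$$

Pair it with $\zeta$ and use $\|e^{s\Delta}\zeta\|_\infty\le a/s$. For the second bound, apply the formula in each variable. ∎

In particular,

$$\|V_h*\zeta\|_\infty\lesssim\|\zeta\|_m\,m(h)/h^2.\tag{2.2}$$

### 2.2. The mild formulation in a moving frame

Fix $\ell>0$ and a terminal time $\bar t$. For $s\le\bar t$, put

$$L_s=\sqrt{\ell^2+\nu(\bar t-s)},\qquad U_s=K^{>L_s}*S_s.$$

Let $Y_s=Y_s(y)$ solve $\dot Y_s=U_s(Y_s)$ with $Y_0=y$. The field $U$ is adapted, smooth and divergence free, so $Y_s$ is an adapted area-preserving diffeomorphism.

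The test function $\phi_s=G_{L_s}(\cdot-Y_s)$ satisfies

$$(\partial_s+\nu\Delta)\phi_s=-U_s(Y_s)\cdot\nabla\phi_s.$$

Since $Y$ is adapted and $C^1$ in time, (1.3) applies. Subtracting the equation for $\xi$ gives, for $t\le\bar t\wedge T$,

$$(G_{L_t}*\zeta_t)(Y_t)=(G_{L_0}*\zeta_0)(y)+\int_0^tE_s\,ds+M^y_t.\tag{2.3}$$

Here $M^y$ is the stochastic integral in (1.3), and

$$E_s=B_K(S_s,S_s;\phi_s)-B_K(\xi_s,\xi_s;\phi_s)-U_s(Y_s)\cdot\langle\zeta_s,\nabla\phi_s\rangle.$$

Identity (2.3) also supplies a version of $M^y_t$ that is continuous in $(t,y)$.

The next two estimates are proved in Section 3.

**Proposition 2.2.** *Let $m$ be a gauge with core $\rho$, and let the function $\xi$ satisfy the bound in (1.4). Let $\mu$ be a finite signed measure with*

$$\|\mu-\xi\|_m\le\Lambda_2,\qquad\sup_x|\mu|(B(x,\rho))\le\Lambda_2\rho^2.\tag{2.4}$$

*For $L\ge\rho/4$ and $y\in\mathbb R^2$, put $U=K^{>L}*\mu$ and $\phi=G_L(\cdot-y)$. Then $\|\nabla U\|_\infty\le C_1$ and*

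$$\big|B_K(\mu,\mu;\phi)-B_K(\xi,\xi;\phi)-U(y)\cdot\langle\mu-\xi,\nabla\phi\rangle\big|\le C_1\frac{m(L)}{L^2},$$

*where $C_1$ depends only on $r,\Lambda,\Lambda_2$.*

**Lemma 2.3.** *Let $(M^y)_{y\in\mathbb R^2}$ be a jointly measurable family of continuous martingales starting at zero. Suppose that their brackets satisfy $\langle M^y\rangle_\infty\le v$ for each $y$ and $\int\langle M^y\rangle_\infty\,dy\le v$, for a constant $v>0$. Then, for $p\ge1$,*

$$\mathbb E\,\mathrm{Leb}\Big\{y:\ \sup_t|M^y_t|\ge\sqrt{8pv\log N}\Big\}\le N^{-p}.$$

### 2.3. A growing gauge: proof of Theorem 1.2

The sign of the vorticity enters only through the inequality

$$|S_t|(B(x,b))\le\Lambda_1\big(b^2+[\zeta_t]_b\big)\qquad(x\in\mathbb R^2).\tag{2.5}$$

For $S_t\ge0$ it holds for every $b$, with $\Lambda_1$ depending only on $\Lambda$, because $\mathbf 1_{B(0,b)}\lesssim b^2G_b$.

Let $A_t=A_0e^{\kappa t}$, with $A_0\ge1$ and $\kappa>0$ to be chosen. The function $m(\ell)/\ell^2$ is continuous and strictly decreasing. Hence $A_tm(\rho_t)=\rho_t^2$ defines a continuous increasing function $\rho_t$. Since $m(\ell)\le\rho\ell$ for $\ell\ge\rho$, we have

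$$\rho\le\rho_t\le A_t\rho.$$

If $\rho_T>1$, then $m\ge A_T^{-2}$, and the conclusion follows from the bound on the total mass. So assume $\rho_T\le1$. Then

$$m_t:=\max\{A_tm,\rho_t^2\}$$

is a gauge with core $\rho_t$. It equals $A_tm$ on $[\rho_t,\infty)$, and $m_t\le A_T^2m$ everywhere.

Define

$$\Theta(t)=\sup_{\ell\ge\rho_t}\frac{[\zeta_t]_\ell}{A_tm(\ell)},\qquad\tau=T\wedge\inf\{t:\Theta(t)\ge1\}.$$

The function $\Theta$ is continuous, because $t\mapsto[\zeta_t]_\ell$ is continuous uniformly in $\ell\ge\rho$. For measure solutions this follows by testing the equation with translates of $\ell^2G_\ell$. For particles it follows from continuity of the paths.

For $s\le\tau$, (2.5) gives $|S_s|(B(x,\rho_s))\le2\Lambda_1\rho_s^2$. Since $\ell^2G_\ell$ increases with $\ell$, it follows that $[\zeta_s]_\ell\lesssim\rho_s^2$ for $\ell\le\rho_s$. Thus (2.4) holds for the gauge $m_s$, with $\Lambda_2$ depending only on $\Lambda$ and $\Lambda_1$. Proposition 2.2 yields

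$$|E_s|\le C_1m_s(L_s)/L_s^2\qquad\text{if }s\le\tau\text{ and }L_s\ge\rho_s/4.\tag{2.6}$$

The essential point is that $C_1$ does not depend on $A_0$ or $\kappa$.

Now take $\ell\ge\rho_\tau$ and $\bar t=\tau$ in (2.3), with $M=0$. We have $L_s\ge\ell\ge\rho_s$, and $Y_\tau$ is onto. Therefore

$$\|G_\ell*\zeta_\tau\|_\infty\le\Big(1+C_1\int_0^\tau A_s\,ds\Big)\frac{m(\ell)}{\ell^2}.$$

With $A_0=4$ and $\kappa=4C_1$, this gives $\Theta(\tau)\le1/2$. Hence $\tau=T$, and $\|\zeta_t\|_m\le\Lambda_2A_T^2$ on $[0,T]$.

For (1.5), use the constant gauge $m\equiv\|\zeta_0\|_*$ when this number lies in $(0,1]$. If it is zero, use $m\equiv\rho^2$ and let $\rho\to0$. If it exceeds one, use the mass bound. ∎

### 2.4. The stochastic term: proof of Theorem 1.3

We prove a statement that will also serve for signed circulations. Theorem 1.3 is the case $\tau_0=T$.

**Proposition 2.4.** *Let $|\gamma_i|\le\Gamma/N$, let the gauge $m$ with core $\rho$ satisfy (1.6), and let $\|\zeta_0\|_m\le R$. Let $\tau_0\le T$ be a stopping time such that (2.5) holds for $t\le\tau_0$ and $\rho\le b\le\rho\log N$. Then*

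$$\sup_{t\le\tau_0}\|\zeta_t\|_m\le C$$

*with probability at least $1-CN^{-q}$, where $C$ also depends on $\Lambda_1$. If $\nu=0$, there is no exceptional event.*

*Proof.* Keep the notation of Section 2.3, with $\tau$ also stopped at $\tau_0$ and with $A_0>R$. Bounded values of $N$ are trivial because $m\ge1/N$. We may thus assume $A_T\le\log N$, so that (2.6) remains valid.

Consider (2.3) for the countable family of parameters

$$\ell\in\{2^k\rho/4:k\ge0\},\qquad\bar t\in\tfrac{\rho^2}{16}\mathbb N_0\cap[0,T+1],$$

and stop the martingales at $\tau\wedge\bar t$. Only the times $s$ with $\rho_s\le4\ell$ will be used. We therefore also stop at the last such time, which is deterministic, and discard $\ell$ if there is none.

At these times the local mass bound gives $\langle|S_s|,|\nabla\phi_s|^2\rangle\lesssim L_s^{-4}$. Consequently

$$\langle M^y\rangle_\infty\le\frac{C\nu}N\int_0^{\bar t}L_s^{-4}\,ds\le v_\ell:=C_2\frac{\nu\wedge\ell^2}{N\ell^4}.$$

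Because $Y_s$ preserves area, $\int|\nabla\phi_s(x)|^2dy=CL_s^{-4}$ for every $x$. After enlarging $C_2$, we also have $\int\langle M^y\rangle_\infty dy\le v_\ell$. The constant $C_2$ is independent of $A_0$ and $\kappa$.

Take $p=q+3$, and call $y$ *good* if $\sup_t|M^y_t|\le\sqrt{8pv_\ell\log N}$. If $\nu=0$, every $y$ is good. By (1.6), a good $y$ satisfies

$$\sup_t|M^y_t|\le C\sqrt p\,m(\ell)/\ell^2.$$

Apply Lemma 2.3 and Markov's inequality, and sum over $(\ell,\bar t)$. Outside an event of probability at most

$$CN^{1-p}\rho^{-4}\le CN^{-q},$$

the points that are not good have area less than $\ell^2/N$, for every pair $(\ell,\bar t)$. We work outside this event.

Given $\ell_*\ge\rho_\tau$, choose a pair in the family with

$$\ell_*/4\le\ell\le\ell_*/2,\qquad\tau\le\bar t<\tau+\rho^2/16.$$

Then $L_\tau\le\ell_*$, so $\|G_{\ell_*}*\zeta_\tau\|_\infty\le\|G_{L_\tau}*\zeta_\tau\|_\infty$. For $s\le\tau$ we have $L_s\ge\ell\ge\rho_s/4$ and

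$$m_s(L_s)/L_s^2\le16A_sm(\ell_*)/\ell_*^2.$$

Every point of the plane lies within $\ell/\sqrt N$ of some $Y_\tau(y)$ with $y$ good. By Lemma 2.1,

$$\|\nabla G_{L_\tau}*\zeta_\tau\|_\infty\lesssim A_\tau m(\ell_*)/\ell_*^3.$$

Use (2.3) at these good points, divide by $A_\tau m(\ell_*)/\ell_*^2$, and take the supremum over $\ell_*$. The result is

$$\Theta(\tau)\le\frac{16R+C\sqrt p}{A_0}+\frac{16C_1}\kappa+\frac C{\sqrt N}.$$

Choose $A_0$ and $\kappa$ large, and then $N$ large. We obtain $\Theta(\tau)\le1/2$, so $\tau=\tau_0$, and we conclude as before. ∎

### 2.5. Conclusion: proof of Corollary 1.4

(a) The relative deviation inequalities of Vapnik and Chervonenkis [BBL, Theorem 5.1], applied to discs, give the following. With probability at least $1-CN^{-q}$, every disc $D$ satisfies

$$|\zeta_0(D)|\lesssim\sigma\Big(\int_D|\xi^{\rm ini}|\Big)^{1/2}+\sigma^2.\tag{2.7}$$

Since $4\pi\ell^2G_\ell=\int_0^\infty\mathbf 1_{B(0,2\ell\sqrt s)}\,e^{-s}ds$, it follows that $\|\zeta_0\|_m\le R$ for a constant $R$ and the gauge

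$$m(\ell)=\sigma\min\{\ell\vee\sigma,1\},\tag{2.8}$$

whose core is $\sigma$. Condition on the initial positions, and apply Theorem 1.3 and (2.2).

(b) Bounded $N$ is trivial, so we may assume that the mesh $a$ is at most one. Then $N\asymp a^{-2}$ and $\gamma_i\lesssim a^2$. On each cell, $\zeta_0$ has zero mass and zero first moment. Taylor's formula gives $[\zeta_0]_\ell\lesssim a^2$ for $\ell\ge a$, and the local mass bound gives the same for $\ell\le a$. Apply Theorem 1.3 and (2.2) with

$$m(\ell)=\max\big\{1/N,\ \sigma\min\{\ell\vee\sigma,\sqrt\nu\}\big\}.$$

This is a constant gauge if $\sqrt\nu\le\sigma$, and a gauge with core $\sigma$ otherwise. ∎

## 3. Technical proofs

### 3.1. Proof of Proposition 2.2

Write $\zeta=\mu-\xi$ and $\vartheta(b)=\min\{b^r,b^{-2}\}$. Note that $m(L)/L^2\le16$.

**Step 1: the velocity at large scales.** Let $w=K^{>L}*\zeta$. Lemma 2.1 gives $\|\nabla^jk_b*\zeta\|_\infty\lesssim m(b)b^{-2-j}$. Integrating over $b\ge L$ and using the properties of $m$, we get

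$$\|\nabla^jw\|_\infty\lesssim\frac{m(L)}{L^{1+j}}\quad(j\ge1),\qquad\|w\|_\infty\lesssim\int_L^\infty\frac{m(b)}{b^2}\,db\lesssim\frac{m(L)}L\Big(1+\log_+\frac1L\Big).\tag{3.1}$$

The kernels $\nabla^jk_b$ have mean zero, so (1.4) gives $\|\nabla^jk_b*\xi\|_\infty\lesssim b^{-j}\vartheta(b)$. Since $\int_0^\infty\vartheta(b)\,db/b<\infty$, we obtain

$$\|\nabla^jU\|_\infty\lesssim L^{1-j}\quad(j\ge1),\qquad\|\nabla(K*\xi)\|_\infty\lesssim1.\tag{3.2}$$

**Step 2: the contribution of $K^{>L}$.** Together with the term containing $U(y)$, this contribution equals

$$\langle\zeta,(U-U(y))\cdot\nabla\phi\rangle+\langle\xi,(w-w(y))\cdot\nabla\phi\rangle+w(y)\cdot\langle\xi,\nabla\phi\rangle.$$

By (3.2), $|(U-U(y))\cdot\nabla\phi|_{L,4}\lesssim1$. Lemma 2.1 therefore bounds the first term by $Cm(L)/L^2$. The second is at most $C\|\nabla w\|_\infty\lesssim m(L)/L^2$. For the third, Hölder continuity gives

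$$|\langle\xi,\nabla\phi\rangle|\lesssim L^{-1}\min\{L^r,1\}.$$

The factor $L^r$ absorbs the logarithm in (3.1), so this term obeys the same bound.

It remains to estimate $B_{K^{<L}}(\zeta,\zeta;\phi)+2B_{K^{<L}}(\zeta,\xi;\phi)$.

**Step 3: dyadic pieces.** Put

$$b_j=2^{-j}L,\qquad J_j=K^{<b_{j-1}}-K^{<b_j}\quad(j\ge1).$$

Then $J_j=b_j^{-1}J(\cdot/b_j)$ for one fixed Schwartz function $J$. For every $k\ge0$,

$$\big\|\nabla^k\big(\nabla\phi-\nabla\phi(\cdot-z)\big)\big\|_{L^1}\lesssim|z|L^{-2-k}.\tag{3.3}$$

Let $\Psi_j(x,x')=J_j(x-x')\cdot(\nabla\phi(x)-\nabla\phi(x'))$, and differentiate it in the variables $x$ and $z=x-x'$. If no $z$-derivative falls on $\nabla\phi(x-z)$, use (3.3). Otherwise use $\|\nabla^k\phi\|_{L^1}\lesssim L^{-k}$, where now $k\ge2$. Since $b_j\le L$, both cases give

$$|\Psi_j|_{b_j,8}\lesssim b_j^2L^{-2}.$$

By Lemma 2.1, if $[\zeta']_b\le a'$ for all $b\le b_j$, then

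$$|B_{J_j}(\zeta,\zeta';\phi)|\lesssim\frac{m(b_j)}{L^2}\,\frac{a'}{b_j^2}.\tag{3.4}$$

**Step 4: the quadratic term.** Let $n\ge0$ be the first index with $b_n\le\rho$. For $1\le j\le n$ we have $b_j>\rho/2$, hence $m(b_j)/b_j^2\le2\rho/b_j$. By (3.4),

$$\sum_{j=1}^n|B_{J_j}(\zeta,\zeta;\phi)|\lesssim\frac{m(L)}{L^2}\sum_{j=1}^n\frac\rho{b_j}\lesssim\frac{m(L)}{L^2}.$$

For the remainder, use $|\nabla^2\phi(x)|\lesssim L^{-4}e^{-|x-y|/L}$ and $L\ge\rho/4$. The mean value theorem gives

$$|B_{K^{<b_n}}(\zeta,\zeta;\phi)|\lesssim\iint L^{-4}e^{-|x-y|/L}\exp\Big(-\frac{|x-x'|^2}{4\rho^2}+\frac{4|x-x'|}\rho\Big)\,d|\zeta|(x')\,d|\zeta|(x).$$

Every disc of radius $\rho$ has $|\zeta|$-mass $O(\rho^2)$. The right side is therefore $O(\rho^2/L^2)$, and $\rho^2\le m(L)$.

**Step 5: the cross term.** Let $b\le L$, and let $f$ be smooth with bounded derivatives and $\|\nabla^kf\|_\infty\le ab^{-k}$ for $k\le4$. Set

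$$F(x)=\int K^{<b}(z)\cdot\big(\nabla\phi(x)-\nabla\phi(x-z)\big)f(x-z)\,dz.$$

Since $\int|z||K^{<b}(z)|\,dz=2b^2$, (3.3) gives $|F|_{b,4}\lesssim ab^2L^{-2}$. By Lemma 2.1,

$$|B_{K^{<b}}(\zeta,f;\phi)|=\tfrac12|\langle\zeta,F\rangle|\lesssim a\,m(b)/L^2.\tag{3.5}$$

Put $\xi^{(j)}=G_{b_j}*\xi$. The quantities $B_{K^{<b_j}}(\zeta,\xi-\xi^{(j)};\phi)$ tend to zero as $j\to\infty$. Telescoping them yields

$$B_{K^{<L}}(\zeta,\xi;\phi)=B_{K^{<L}}(\zeta,\xi^{(0)};\phi)+\sum_{j\ge1}B_{K^{<b_j}}(\zeta,\xi^{(j)}-\xi^{(j-1)};\phi)+\sum_{j\ge1}B_{J_j}(\zeta,\xi-\xi^{(j-1)};\phi).$$

Apply (3.5) to the first term with $a\lesssim1$, and to the terms of the first sum with $a\lesssim\vartheta(b_j)$. Apply (3.4) to the second sum with $a'\lesssim b_j^2\vartheta(b_j)$. These bounds on $a$ and $a'$ follow from the Hölder norm of $\xi$ when $b_j\le1$, and from its $L^1$ norm otherwise.

Finally, $m(b_j)\le m(L)$, and $\sum_j\vartheta(b_j)\lesssim1$ uniformly in $L$. The total is $O(m(L)/L^2)$. ∎

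### 3.2. Proof of Lemma 2.3

Let $\lambda^2=2pv\log N$. By Doob's inequality, $|M^y|$ reaches $\lambda$ with probability at most $\mathbb E\langle M^y\rangle_\infty/\lambda^2$. Conditionally on the past at that time, the exponential martingale inequality bounds the probability of a further displacement $\lambda$ by $2e^{-\lambda^2/2v}=2N^{-p}$. Integrating over $y$, the expected area in question is at most $2N^{-p}v/\lambda^2\le N^{-p}$. ∎

### 3.3. Individual vortices

The following lemma is used in both appendices. Let $\Phi_t$ be the flow of $u$. By (3.2), it is bi-Lipschitz uniformly in $\nu$ and $t\le T$.

**Lemma 3.1.** *Let $1/(\Gamma N)\le|\gamma_i|\le\Gamma/N$, and let $m$ be a gauge with $n:=N\rho^2\ge1$. Suppose that, up to a stopping time $\tau_0\le T$, the pair $(S_t,\xi_t)$ satisfies (2.4) and vortices of opposite signs are more than $4\rho$ apart. Then, with probability at least $1-CN^{-q}$, and surely if $\nu=0$,*

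$$\max_i\sup_{t\le\tau_0}|X^i_t-\Phi_t(X^i_0)|\le Cn^3\Big(\rho+\frac{\nu\log N}\rho\Big)+C\int_\rho^\infty\frac{m(b)}{b^2}\,db.$$

*Here $C$ also depends on $\Lambda_2$.*

*Proof.* Let $U_t=K^{>\rho}*S_t$. By (3.1), (3.2) and $\|K^{<\rho}\|_{L^1}\lesssim\rho$,

$$\|\nabla U_t\|_\infty\lesssim1,\qquad\|U_t-u_t\|_\infty\lesssim\rho+\int_\rho^\infty\frac{m(b)}{b^2}\,db.\tag{3.6}$$

Divide time into steps of length

$$\theta=\frac{c\rho^2}{n^3(\rho^2+\nu\log N)},$$

with $c$ small. Fix a vortex $i$ and a step starting at $t_k<\tau_0$. Let $Y$ follow $U$ from $Y_{t_k}=X^i_{t_k}$.

At time $t_k$, the disc $B(Y,2\rho)$ contains $O(n)$ vortices. Hence $\{\rho<|x-Y|<2\rho\}$ contains an empty concentric annulus of width comparable to $\rho/n$. Choose a radial function $\psi\ge0$ such that $\psi(\cdot-Y)$ is supported in this annulus and equals one on its middle circle, with

$$|\nabla\psi|\lesssim n/\rho,\qquad|\nabla^2\psi|\lesssim n^2/\rho^2.$$

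The process $Z_s=\langle S_s,\psi(\cdot-Y_s)\rangle$ starts at zero. Writing $\psi$ for the translated function, its drift is

$$\langle S,(U-U(Y))\cdot\nabla\psi\rangle+B_{K^{<\rho}}(S,S;\psi)+\nu\langle S,\Delta\psi\rangle=O\big(n^2(\rho^2+\nu)\big).$$

Its bracket over the step is $O(\theta\nu n^2/N)$. There are only polynomially many pairs $(i,k)$. For $c$ small, the exponential martingale inequality thus gives $|Z_s|<1/(\Gamma N)$ for all of them, outside an event of probability $CN^{-q}$.

All vortices in the support of $\psi$ have the same sign, so none can reach the middle circle. Therefore $|X^i_s-Y_s|\le2\rho$ during the step. Gronwall's lemma, summed over the steps, bounds the total error by $C(\rho/\theta+\sup_t\|U_t-u_t\|_\infty)$. ∎

## Appendix A. Vorticity of variable sign

Let $\xi^{\rm ini}\not\equiv0$ be of class $C^2$ with compact support. Draw the $X_0^i$ independently with density $|\xi^{\rm ini}|/\|\xi^{\rm ini}\|_{L^1}$, and set

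$$\gamma_i=\gamma\,\mathrm{sign}\,\xi^{\rm ini}(X^i_0),\qquad\gamma=\|\xi^{\rm ini}\|_{L^1}/N.$$

**Theorem A.1.** *For every $\nu\in[0,1]$, with probability at least $1-CN^{-1/4}$, system (1.2) has a solution on $[0,T]$ and*

$$\sup_{t\le T}\|V_h*(S_t-\xi_t)\|_\infty\le C\sqrt{\frac{\log N}{Nh^2}}\qquad\text{for all }h\in[\sigma,1].$$

*The constant is independent of $\nu$.*

*Proof.* Take $N$ large and use the gauge (2.8). Apply the inequality behind (2.7) to the intersections of discs with $\{\xi^{\rm ini}>0\}$ and with $\{\xi^{\rm ini}<0\}$. Outside an event of probability $C/N$,

$$\|\zeta_0\|_m\le R,\qquad\sup_x|S_0|(B(x,\sigma))\le R\sigma^2.$$

We condition on the initial positions. By Proposition 2.4 and (2.2), it suffices to propagate (2.5). When $\nu$ is small, the two signs never meet. When $\nu$ is larger, the noise separates close pairs.

### A.1. Small viscosity: $\nu\le N^{-24/25}$

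We first show that

$$\int\xi^{\rm ini}_+(x)\,\xi^{\rm ini}_-(x+z)\,dx\lesssim|z|^3\qquad(|z|\le1).$$

Let $f$ be the restriction of $\xi^{\rm ini}$ to a line parallel to $z$. If $f_+(s)f_-(s+|z|)\ne0$, then $f$ has a zero $s_0\in[s,s+|z|]$, and both factors are at most $|z|(|f'(s_0)|+C|z|)$.

For $a\ge|z|$, Rolle's theorem shows that there are $O(1/a)$ zeros with $a\le|f'|\le2a$. They contribute $O(a|z|^3)$ to the integral along the line. The zeros with $|f'|\le|z|$ contribute $O(|z|^4)$. Summing over dyadic $a$ and integrating over the lines proves the claim.

Put $d=N^{-9/20}$. The probability that two vortices of opposite signs start within distance $d$ is thus $O(N^2d^5)=O(N^{-1/4})$. We discard this event.

Let $C_3\ge1$ bound the Lipschitz constants of $\Phi_t^{-1}$, and put $d'=d/(4C_3)$. Let $\tau_0$ be the first time that two vortices of opposite signs are at distance $d'$, capped at $T$.

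Suppose that $t\le\tau_0$, that $\sigma\le b\le\sigma\log N$, and that $B(x,b)$ contains a vortex. Then all vortices in $B(x,d'/2)$ have its sign, so

$$|S_t|(B(x,b))\lesssim b^2|G_b*S_t(x)|+e^{-d'^2/16b^2}\lesssim b^2+[\zeta_t]_b.$$

This is (2.5). Proposition 2.4 gives $\|\zeta_t\|_m\le C$ up to $\tau_0$, with probability $1-O(1/N)$.

Apply Lemma 3.1, stopping also if this bound fails. With probability $1-O(1/N)$,

$$\max_i\sup_{t\le\tau_0}|X^i_t-\Phi_t(X^i_0)|\lesssim N^{-23/50}(\log N)^4=o(d).$$

At time $\tau_0$, opposite vortices are therefore at least $2d'$ apart. Hence $\tau_0=T$.

For $\nu=0$ we must also check existence. The argument is then deterministic and applies on every compact subinterval of the maximal interval of existence. It keeps all positions bounded and opposite vortices separated. Conservation of $\sum_{i\ne j}\gamma_i\gamma_j\log|X^i-X^j|$ then bounds the remaining distances from below, so the solution extends to time $T$.

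### A.2. Larger viscosity: $\nu\ge N^{-24/25}$

Let $D_t=\|G_\sigma*|S_t|\|_\infty$ and $\bar D_t=\bar D_0e^{\kappa't}$, with large constants $\bar D_0,\kappa'$ to be chosen. Let $\tau_0$ be the first time that $D_t\ge\bar D_t$, capped at $T$.

Inequality (2.5) holds up to $\tau_0$, so Proposition 2.4 applies. It remains to show that $\tau_0=T$ with high probability. In this subsection, constants implicit in $\lesssim$ may depend on $\bar D_T$, while $C_4$ and $C_5$ do not.

Write the drift of $X^i$ as $u(X^i)+w_i$. On the event of Proposition 2.4, (3.6) and the local mass bound give

$$|w_i|\lesssim\sigma\log N+a_i,\qquad a_i:=\gamma\sum_{j\ne i}\frac{\mathbf 1_{|X^i-X^j|\le\sigma}}{|X^i-X^j|}.\tag{A.1}$$

For $\bar t\in\frac{\sigma^2}2\mathbb N_0\cap[0,T+1]$ and $y\in\mathbb R^2$, put

$$L_s^2=\frac{\sigma^2}2+\nu(\bar t-s),\qquad Y_s=\Phi_s(y),\qquad\phi_s=G_{L_s}(\cdot-Y_s),$$

$$\psi_s(x)=L_s^{-3}\exp\Big(-\sqrt{1+|x-Y_s|^2/L_s^2}\Big).$$

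Then $|\nabla\phi_s|\lesssim\psi_s$. Stop all processes at $t=\tau_0\wedge\bar t$, and define

$$P=\int_0^t\frac{ds}{L_s}\lesssim\nu^{-1/2},\qquad I=\int_0^t\gamma\sum_ia_i\,\psi_s(X^i_s)\,ds.$$

The integral $I$ is finite because there are no collisions. Itô's formula for $|S|=\gamma\sum_i\delta_{X^i}$, the Lipschitz bound on $u$, and (A.1) give

$$\langle|S_t|,\phi_t\rangle\le C_4R+C_4\int_0^tD_s\,ds+O\big(\sigma P\log N+I\big)+M_t.\tag{A.2}$$

Here $M$ is a martingale. Its bracket, and the integral of its bracket over $y$, are at most $C_4\bar D_T/(N\sigma^2)$.

To estimate $I$, we use the standard device of applying Itô's formula to the distance between two particles. Let $\chi$ equal $|x|$ on $B(0,\sigma)$, be smooth away from the origin, and vanish outside $B(0,2\sigma)$. We can choose it so that

$$|\chi|\lesssim\sigma,\qquad|\nabla\chi|\lesssim1,\qquad\Delta\chi\ge|x|^{-1}\mathbf 1_{|x|\le\sigma}-C\sigma^{-1}\mathbf 1_{|x|\le2\sigma}.$$

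The process

$$H_s=\gamma^2\sum_{i\ne j}\psi_s(X^i_s)\,\chi(X^i_s-X^j_s)$$

has drift

$$\gamma^2\sum_{i\ne j}\Big[2\nu\psi\Delta\chi+2\nu\nabla\psi\cdot\nabla\chi+\chi(\partial_s+u\cdot\nabla+\nu\Delta)\psi+\psi\nabla\chi\cdot\big(u(X^i)-u(X^j)\big)+\chi\,w_i\cdot\nabla\psi+\psi\nabla\chi\cdot(w_i-w_j)\Big].$$

We use the following facts.

- Before $\tau_0$, $\gamma\sum_j\mathbf 1_{|X^i-X^j|\le2\sigma}\lesssim\sigma^2$.
- For $k=1,2$, $|\nabla^k\psi|\lesssim\sigma^{-k}\psi$. In particular, $\psi$ changes by a bounded factor over distance $2\sigma$.
- $|(\partial_s+u\cdot\nabla)\psi|\lesssim\nu\sigma^{-2}(1+|x-Y_s|/L_s)\psi$.
- $\langle|S_s|,(1+|\cdot-Y_s|/L_s)\psi_s\rangle\lesssim1/L_s$.

After integration in time, the first term of the drift is at least $2\nu I-O(\nu\sigma P)$. The next three are $O(\nu\sigma P)$. By (A.1), the last two are $O(\sigma^2I+\sigma^3P\log N)$. Also $|H_s|\lesssim\sigma^2$.

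Moreover, $|\nabla_{X^i}H|\lesssim\gamma\sigma^2\psi_s(X^i)$. The martingale part $M'$ of $H$ therefore has bracket $O(\sigma^2/N)$, and the integral of this bracket over $y$ has the same bound.

Apply Lemma 2.3 to $M$ and $M'$ with $p=4$, and sum over $\bar t$. Outside an event of probability $O(1/N)$, for every $\bar t$ and all $y$ outside a set of area $\sigma^2/N$,

$$\sup|M|\le C_5\bar D_T^{1/2},\qquad\sup|M'|\lesssim\sigma^2.$$

For these $y$, since $\sigma^2\log N=o(\nu)$, the identity for $H$ yields

$$I\lesssim\sigma P+\sigma^2/\nu.$$

The error term in (A.2) is thus $O(\sigma\nu^{-1/2}\log N)=o(1)$.

Choose $\bar t\in[\tau_0,\tau_0+\sigma^2/2)$, so that $L_{\tau_0}\le\sigma$. Every point lies within $\sigma/\sqrt N$ of $\Phi_{\tau_0}(y)$ for one of the above $y$. In addition, $\|\nabla G_{L_{\tau_0}}*|S_{\tau_0}|\|_\infty\lesssim1/\sigma$. Hence

$$D_{\tau_0}\le C_4R+\frac{C_4}{\kappa'}\bar D_{\tau_0}+C_5\big(\bar D_0e^{\kappa'T}\big)^{1/2}+o(1).$$

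Take $\kappa'=4C_4$, then $\bar D_0$ large, and finally $N$ large. This gives $D_{\tau_0}<\bar D_{\tau_0}$, so $\tau_0=T$. ∎

## Appendix B. Geometric consequences of the uniform estimates

Weak convergence says nothing about a single small disc or a single vortex. The local law controls all of them at once.

**Proposition B.1.** *Let $\nu=0$, $0<\gamma_i\le\Gamma/N$ and $\|S_0-\xi^{\rm ini}\|_*\le R/N$. For every $t\le T$ and every disc $D$ of radius $a\ge N^{-1/2}$,*

$$\Big|S_t(D)-\int_D\xi_t\Big|\le\frac{Ca}{\sqrt N}.$$

*If also $\gamma_i\ge1/(\Gamma N)$ for all $i$, then*

$$\max_i\sup_{t\le T}|X^i_t-\Phi_t(X^i_0)|\le CN^{-1/2}.$$

*Proof.* Put $\rho=N^{-1/2}$. By (1.5), $\|\zeta_t\|_*\lesssim\rho^2$. The second assertion is Lemma 3.1 with $m\equiv\rho^2$.

For the first, take $V$ supported in the unit disc. For a disc $D'$ of radius at most $2a$, put $f_b=V_b*\mathbf 1_{D'}$. Then

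$$|f_b-f_{2b}|_{b,4}\lesssim ab\quad(b\le a),\qquad|f_b|_{b,4}\lesssim a^2.$$

Sum Lemma 2.1 over the dyadic scales from $\rho$ to $a$. This gives $|\langle\zeta_t,f_\rho\rangle|\lesssim a\rho$.

The function $\mathbf 1_D$ lies between the two functions $f_\rho$ associated with the concentric discs of radii $a\pm\rho$. Their integrals against $\xi_t$ differ from $\int_D\xi_t$ by $O(a\rho)$. Since $S_t\ge0$, the assertion follows. ∎

For equal circulations, the counting error in a disc is thus at most a constant times its perimeter, measured in interparticle distances. Where $\xi_t$ is bounded below, there are no holes larger than $CN^{-1/2}$.

For the independent data of Corollary 1.4(a) or Theorem A.1 with $\nu=0$, Lemma 3.1 applies with $n=\log N$. On the events constructed in their proofs, all $N$ vortices stay within $C(\log N)^{7/2}N^{-1/2}$ of their fluid trajectories.
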